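\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{prob}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\GA}{\textup{GA}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\TA}{\textup{T}}
\newcommand{\LND}{\textup{LND}}
\newcommand{\GLIN}{\textup{GLIN}}
\newcommand{\GLND}{\textup{GLND}}
\newcommand{\GLFD}{\textup{GLFD}}
\newcommand{\GLF}{\textup{GLF}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Res}{\operatorname{Res}}

\title{An exponential automorphism which is not a product of linearizable ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

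\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of characteristic zero and $n\geq 3$. We give an explicit locally nilpotent derivation $D$ of $k^{[n]}$ such that the unipotent group $U=\{\exp(aD)\mid a\in\ker D\}$ is a free factor of the polynomial automorphism group, with all tame maps in the other factor. Thus no nontrivial element of $U$ is a product of linearizable automorphisms, and the group generated by all $\Ga$-actions is not perfect. In the other direction, some conjugate of $2I$ is not a product of exponentials and linear maps, so these do not generate a normal subgroup. Over $\C$ we prove that every inclusion in the chain of subgroups considered by Maubach and Poloni is strict.
\end{abstract}

\section{Preliminaries}\label{pre}

\subsection{Introduction}

Which natural classes of maps generate the group $\GA_n(k)$ of polynomial automorphisms? For $n=1$ all automorphisms are affine, and for $n=2$ they are all tame, by the theorem of Jung and van der Kulk \cite{Jung,Kulk}. For $n=3$ the tame maps do not suffice, since Shestakov and Umirbaev \cite{SU} proved that the Nagata automorphism $N$ is wild.

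Two larger classes do not depend on a choice of coordinates. The first consists of the \emph{exponentials} $\exp(E)$ of locally nilpotent derivations. Together with the linear maps they generate a group $\GLND_n(k)$. The second consists of the \emph{linearizable} automorphisms, which generate the normal closure $\GLIN_n(k)$ of $\GL_n(k)$. Maubach and Poloni \cite{MP} found a link between the two. If $E$ is homogeneous of nonzero degree, then $\exp(E)$ is \emph{shifted linearizable}: its product with a suitable linear map is linearizable. In particular $N\in\GLIN_3(\C)$. This leaves two questions.
\begin{enumerate}
\item Is every exponential a product of linearizable automorphisms?
\item Is every linearizable automorphism a product of exponentials and linear maps?
\end{enumerate}
The first is a special case of the conjecture $\GLIN_n=\GA_n$ of \cite{MP}. The second is equivalent to the question, also raised there, whether $\GLND_n$ is normal.

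We show that both answers are negative for every $n\geq3$. In dimension three, put
\[
T=XZ-Y^{27},\qquad c=T(T-1)(T-2)(T-4),
\]
\[
x=\frac{(cY+X+X^2)^{27}+c^{27}T}{X}\in k[X,Y,Z],
\]
and let $D$ be the Jacobian derivation $f\mapsto J(T,x,f)$. It is locally nilpotent, with kernel $k[T,x]$. Theorem \ref{free} says that for this $D$, and for its analogue in each higher dimension,
\[
\GA_n(k)=\{\exp(aD)\mid a\in\ker D\}\ *\ H,
\]
where the subgroup $H$ contains all tame automorphisms. So there is a homomorphism $\GA_n(k)\to(k,+)$ which is bijective on the $\Ga$-action $\{\exp(\lambda D)\}$ and trivial on every conjugate of a tame map. The second question is answered in theorem \ref{chain}. That theorem also gives an automorphism of order four which is not a product of exponentials and linearizable maps, and it decides all the inclusions listed in \cite[section 4]{MP}.

Earlier work on normal subgroups mostly concerns tame groups. The special automorphism group of the plane is not simple \cite{Dan,FL}, and neither is the special tame group in dimension three \cite{LP}. Lewis \cite{Lew} showed that many single automorphisms have the same normal closure as $\textup{SL}_n$. For closed normal subgroups see \cite{FK,Bla}, and for finite fields see \cite{MW,Bla}. In characteristic zero we know of no published example of an automorphism outside $\GLIN_n$ or outside $\GLND_n$. The closest results are on Cremona groups, whose large quotients \cite{BLZ,LS} come from birational geometry.

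Our proofs are elementary, and several ingredients are borrowed. The derivation $D$ comes from Freudenburg's local slice construction \cite{Fre97}, and we use the description of that construction by Danielewski surfaces, due to Daigle \cite{Dai} (see also \cite{ML}). Combining the degree function of a derivation with Mason's Wronskian argument is a standard technique \cite{Fre06}. Lemma \ref{extract} is a lower bound for degrees in the spirit of \cite{SU}. The passage from nested partitions to a tree goes back to Dunwoody \cite{Dun}.

Section \ref{pre} fixes notation. In section \ref{walls} we sort all locally nilpotent derivations into the vertices of a tree. Section \ref{main} contains the main step: a resultant estimate shows that the vertex of $D$ contains only derivations with the same kernel as $D$. In section \ref{final} we compare the known candidates for generating sets.

\subsection{Notations and definitions}

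Throughout, $k$ has characteristic zero, $n\geq 3$, $r=n-2$ and $m=27$. We put
\[
A=k[X,Y,Z,T_2,\ldots,T_r]=k^{[n]},\qquad T_1=XZ-Y^m,
\]
\[
R=k[T_1,\ldots,T_r],\qquad L=\Frac R,\qquad A_L=L\otimes_RA .
\]
We regard $G=\GA_n(k)$ as the group of $k$-algebra automorphisms of $A$. Its tame subgroup is $\TA_n(k)$, and $\Jac(g)\in k^*$ is the Jacobian determinant of $g\in G$.

Since $A=R[X,Y,Z]/(XZ-Y^m-T_1)$, each prime element $\pi$ of $R$ stays prime in $A$, and $A\cap L=R$. An element of $A$ is \emph{primitive} if no such $\pi$ divides it. Every nonzero element of $A_L$ has a primitive $L^*$-multiple. We will use three easy facts.
\begin{itemize}
\item If $f$ is primitive, $g\in A_L$ and $fg\in A$, then $g\in A$.
\item If $f \bmod\pi$ is transcendental over $R/\pi$ for all $\pi$, then $A\cap L[f]=R[f]$.
\item If some $R$-derivation of $A$ maps $f$ outside $\pi A$, then $f\bmod\pi$ is transcendental over $R/\pi$.
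\end{itemize}

Write $J(f_1,\ldots,f_n)$ for the Jacobian determinant, and put
\[
\{f,g\}=\pm J(T_1,\ldots,T_r,f,g),\qquad D_f=\{f,\cdot\,\},
\]
with the sign fixed by $\{X,Y\}=X$.

Let $\LND$ be the set of \emph{nonzero} locally nilpotent derivations of $A$. For $E\in\LND$ and $f\neq0$, let $\deg_Ef$ be the largest $i$ with $E^if\neq0$. The following facts can be found in \cite{Fre06}. The function $\deg_E$ is a degree function, so it is additive on products. The ring $\ker E$ is algebraically closed in $A$ and has transcendence degree $n-1$. Its fraction field is the field of constants of $E$ in $\Frac A$. Finally, $E$ has divergence zero. When $E$ is understood we write
\[
d=\deg_E,\qquad \sigma=d(T_1)+\cdots+d(T_r).
\]

\subsection{Two basic estimates}

\begin{lemma}\label{basic}
Let $E\in\LND$, and let $f,g,y,c\in A$ be nonzero. Then
\begin{enumerate}
\item $d(\{f,g\})\leq\sigma+d(f)+d(g)$;
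\item $d(y^m+c^mT_1)\geq(m-2)\max(d(y),d(c))-d(T_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $E$ has divergence zero, $EJ(f_1,\ldots,f_n)=\sum_iJ(f_1,\ldots,Ef_i,\ldots,f_n)$. This gives (1).

For (2), put $p=y^m$ and $q=c^mT_1$. Then $p+q\neq0$, because $T_1$ is prime. The claim is clear unless $d(p+q)<d(p)=d(q)$. In that case $(p+q)/q$ is not a constant of $E$, so
\[
pE(q)-qE(p)=(p+q)E(q)-qE(p+q)
\]
is nonzero. It is divisible by $(yc)^{m-1}$, whence $(m-1)(d(y)+d(c))\leq d(p+q)+m\,d(y)$. Now substitute $d(c)=d(y)-d(T_1)/m$.
\end{proof}

\section{A tree of locally nilpotent derivations}\label{walls}

\subsection{Definition}

\begin{definition}
A \emph{triple} with \emph{constant} $c\in R\setminus\{0\}$ consists of primitive elements $x,y,z\in A$ such that
\[
A_L=L[x,y,z],\qquad xz=y^m+c^mT_1,\qquad \{x,y\}=\pm cx .
\]
It is \emph{thick} if $d(c)\geq\sigma$ for every $E\in\LND$.
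\end{definition}

For example, $(X,Y,Z)$ is a triple with constant $1$. If $(x,y,z)$ is a triple, then so is $(z,y,x)$. The derivation $D_x$ is locally nilpotent, since it kills $R[x]$ and
\[
D_x(y)=\pm cx,\qquad D_x(z)=\pm mcy^{m-1}.
\]
A triple is thick if $c$ is divisible by a product $\prod_{i=1}^r(T_i-\alpha_i)$ with $\alpha_i\in k$, or by a nonconstant polynomial in $T_1T_2\cdots T_r$.

\begin{lemma}\label{move}
Let $(x,y,z)$ be a triple with constant $c$, and let $Q\in xL[x]$. Choose $\lambda\in L^*$ such that $y'=\lambda(y-Q)$ is primitive. Put $c'=\lambda c$ and $z'=(y'^m+c'^mT_1)/x$. Then $(x,y',z')$ is a triple with constant $c'$.
\end{lemma}

\begin{proof}
We have $z'\in\lambda^mz+L[x,y]$, so $A_L=L[x,y',z']$. Also $\{x,y'\}=\pm c'x$. Since $x$ is primitive, it follows first that $c'\in R$ and then that $z'\in A$. Suppose that a prime $\pi$ of $R$ divides $z'$. Then it divides $D_x(z')=\pm mc'y'^{m-1}$, hence $c'$, hence $y'^m=xz'-c'^mT_1$. This is a contradiction.
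\end{proof}

Given a triple, each nonzero $f\in A$ is a Laurent polynomial $\sum_if_i(y)x^i$ with $f_i\in L[y]$. For $i<0$ the term $f_i(y)x^i$ lies in $z^{-i}L[y]$. Put
\[
N_x(f)=\max\{i\mid f_i\neq0\},\qquad N_z(f)=-\min\{i\mid f_i\neq0\}.
\]
We call $f$ \emph{$z$-heavy} if $N_z(f)\geq1$ and $N_x(f)\leq7N_z(f)$, and we define \emph{$x$-heavy} symmetrically. Every $f\notin L[y]$ is heavy in at least one of the two senses.

\subsection{The two sides of a thick triple}

Fix a triple $(x,y,z)$. For $E\in\LND$ put
\[
h=h(E)=\sigma+d(y).
\]
Then $h\geq1$. Indeed, otherwise $E$ would kill $R[y]$, hence $xz$, hence $x$ and $z$. It follows that $\ker E\not\subseteq L[y]$, since an inclusion would make $R[y]$ algebraic over $\ker E$.

\begin{lemma}\label{extract}
If $f\in A$ is nonzero and $N_z(f)\geq0$, then
\[
d(f)\geq N_z(f)\,d(z)-\bigl(N_x(f)+N_z(f)\bigr)h .
\]
The same holds with $x$ and $z$ interchanged.
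\end{lemma}

\begin{proof}
Lemma \ref{basic}(1) applied to $\{x,y\}=\pm cx$ gives $d(c)\leq h$. By the same lemma, each operator $D_y+ic$ with $i\in\Z$ raises $d$ by at most $h$. The terms $f_i(y)x^i$ are eigenvectors of $D_y$, with the distinct eigenvalues $\mp ic$. So a product of $N_x(f)+N_z(f)$ such operators kills all terms of $f$ but the lowest. It maps $f$ to a nonzero element $z^{N_z(f)}g$ of $A$, with $g\in L[y]$. As $z$ is primitive, $g\in A$. Hence this element has degree at least $N_z(f)d(z)$.
\end{proof}

\begin{corollary}\label{sides}
Let the triple be thick. Then $\LND$ is the disjoint union of
\[
S_x=\{E\mid \ker E\text{ contains an $x$-heavy element}\}
\]
and of the analogous set $S_z$. If $E\in S_x$ and $f$ is $z$-heavy, then $\deg_Ef\geq2h(E)$, and symmetrically. Moreover $D_x\in S_x$, $D_z\in S_z$ and $h(D_x)=h(D_z)=1$.
\end{corollary}

\begin{proof}
Let $E\in\LND$. By thickness, $\max(d(y),d(c))$ is at least $d(T_1)$ and at least $h/2$. So lemma \ref{basic}(2) gives
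\[
d(x)+d(z)\geq(m-3)h/2=12h .
\]
Choose $g\in\ker E\setminus L[y]$. By symmetry we may assume $N_x(g)\geq\max(1,N_z(g))$, so that $E\in S_x$. Lemma \ref{extract} applied to $g$ gives $d(x)\leq2h$. Hence $d(z)\geq10h$. For $z$-heavy $f$ the same lemma now gives $d(f)\geq N_z(f)(10h-8h)\geq2h$. In particular $E\notin S_z$. The last assertion is clear.
\end{proof}

\subsection{Building the tree}

To a thick triple we attach the ring $W=A\cap L[y]=A\cap L(y)$. It is algebraically closed in $A$ and has transcendence degree $n-1$. Inverting its nonzero elements turns $A$ into $L(y)[x,x^{-1}]$. The units of this Laurent ring determine its grading over $\Frac W=L(y)$ up to sign. So the two notions of heaviness, and the unordered pair $\{S_x,S_z\}$, depend only on $W$.

\begin{definition}
A \emph{wall} is a subring $g(W)$ of $A$, where $g\in G$ and $W$ is attached to a thick triple. Its \emph{sides} are $gS_xg^{-1}$ and $gS_zg^{-1}$. Two elements of $\LND$ are \emph{equivalent} if no wall separates them.
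\end{definition}

By the preceding remark, the sides of a wall are well defined. For each wall $W$ choose one description by an automorphism and a thick triple. Transporting $h$ gives a function $h_W:\LND\to\Z_{\geq1}$. Transporting $T_1,\ldots,T_r,y$ gives $n-1$ algebraically independent elements of $W$, whose $E$-degrees are at most $h_W(E)$ for all $E$. What follows holds for any such choice.

\begin{lemma}\label{nested}
Let $W\neq W'$ be walls. There are a side $S$ of $W$ and a side $S'$ of $W'$ such that $h_{W'}\geq2h_W$ on $S$ and $h_W\geq2h_{W'}$ on $S'$. In particular $S\cap S'=\emptyset$.
\end{lemma}

\begin{proof}
Both walls are algebraically closed in $A$, of transcendence degree $n-1$. So one of the $n-1$ distinguished elements of $W'$ is outside $W$, and is therefore heavy for $W$. Corollary \ref{sides} provides $S$. We obtain $S'$ in the same way.
\end{proof}

\begin{lemma}\label{finite}
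Let $E,E'\in\LND$, and let $f_1,\ldots,f_{n-1}\in\ker E'$ be algebraically independent. Then at most $\frac12\max_i\deg_Ef_i$ walls separate $E$ from $E'$.
\end{lemma}

\begin{proof}
Let $W$ separate them. Since $\ker E'\not\subseteq W$, some $f_i$ lies outside $W$. It is heavy for the side of $E'$, so $2h_W(E)\leq\deg_Ef_i$. If $W'$ is another separating wall, then each of the disjoint sides $S,S'$ of lemma \ref{nested} contains one of $E,E'$. So one of them contains $E$, and $h_W(E)\neq h_{W'}(E)$. Thus the numbers $h_W(E)$ are distinct positive integers with the stated bound.
\end{proof}

\begin{theorem}\label{tree}
Join two equivalence classes by an edge if exactly one wall separates them. The resulting graph is a tree on which $G$ acts, and its edges correspond bijectively to the walls. The wall of a thick triple $(x,y,z)$ joins the classes of $D_x$ and $D_z$.
\end{theorem}

\begin{proof}
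Let $W$ be a wall, and let $D_1,D_2$ be the transports of $D_x,D_z$. They lie on opposite sides of $W$. No other wall $W'$ separates them: as $h_W(D_i)=1$, neither lies in the side $S'$ of lemma \ref{nested}.

Now let $E,E'$ be inequivalent. Among the walls separating them choose $W$ with $h_W(E)$ minimal, and number the $D_i$ so that $D_1$ is on the side of $E$. We claim that $E$ is equivalent to $D_1$. Suppose that a wall $W'\neq W$ separates these two. Then $E\in S'$, so $h_{W'}(E)<h_W(E)$. Moreover $E\notin S$, hence $E'\in S$, hence $E'\notin S'$. So $W'$ separates $E$ from $E'$, contrary to the choice of $W$.

It follows that $D_2$ is separated from $E'$ by one wall fewer than $E$ is. By lemma \ref{finite} and induction, the graph is connected. If $W$ is the only wall between $E$ and $E'$, their classes are those of $D_1$ and $D_2$. So each wall belongs to exactly one edge. A closed path crosses each wall an even number of times, and therefore there are no cycles.
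\end{proof}

\begin{corollary}\label{base}
All nonzero derivations with constant coefficients lie in one vertex $v_0$, which also contains $D_X$ and $D_Z$. The group $\TA_n(k)$ fixes $v_0$, and the distance from $v_0$ to $gv_0$ is at most $\deg g$ for $g\in G$.
\end{corollary}

\begin{proof}
Apply lemma \ref{finite}. The kernel of a constant derivation is generated by linear forms. The kernel of $D_X$ contains $X,T_1,\ldots,T_r$, which have degree at most one for $\partial_Z$, and similarly for $D_Z$. The kernel of $g\partial_Xg^{-1}$ contains $n-1$ components of $g$. Finally, affine maps permute the constant derivations, and an elementary map commutes with a partial derivative.
\end{proof}

\section{Why is $\exp(D)$ not a product of linearizable maps?}\label{main}

\subsection{The derivation $D$}

For $1\leq i\leq r$ let $\Omega_i=\{0,1,\ldots,i+1\}\cup\{i+3\}$. These sets have distinct sizes $4,5,\ldots$, and none is preserved by a nontrivial affine map of $k$. Throughout this section
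\[
c=\prod_{i=1}^r\prod_{\alpha\in\Omega_i}(T_i-\alpha),\qquad
y=cY+X+X^2,\qquad z=X,\qquad x=\frac{y^m+c^mT_1}{X},
\]
\[
D=D_x,\qquad K=R[x],\qquad U=\{\exp(aD)\mid a\in K\}.
\]
Here $(x,y,z)$ is a triple: apply lemma \ref{move} to $(X,Y,Z)$ with $Q=-(X+X^2)/c$, and reverse the order. For every $E\in\LND$ we have $d(c)\geq4\sigma$. Modulo a prime $\pi\mid c$,
\begin{equation}\label{red}
x\equiv X^{m-1}(1+X)^m,\qquad y\equiv X+X^2 .
\end{equation}
If $\pi\nmid c$, then $D_y(x)\notin\pi A$. So $x$ is transcendental modulo every prime of $R$, and
\[
\ker D=A\cap L(x)=A\cap L[x]=K .
\]

\begin{lemma}\label{divis}
Let $f\in A$ have degree $\ell\geq1$ as a polynomial in $y$ over $L[x,x^{-1}]$. Let $a$ be its leading coefficient and put $j=-\operatorname{ord}_{x=0}a$. Then $j<\ell$, and
\[
D^\ell f=\pm\ell!\,(cx)^\ell a
\]
is divisible in $K$ by $c^{\lceil\ell/2\rceil}x^{\ell-j}$.
\end{lemma}

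\begin{proof}
If $j>0$, the coefficient of $x^{-j}$ in $f$ is a nonzero multiple of $(y^m+c^mT_1)^j$, so $mj\leq\ell$. The formula follows from $D=\pm cx\,\partial/\partial y$, and it gives the divisibility by $x^{\ell-j}$.

Let $\pi\mid c$ be prime and $\kappa=\Frac(R/\pi)$. The ring $K_{(\pi)}$ is a discrete valuation ring with residue field $\kappa(\bar x)$. Write $f=\pi^{-N}P(y)$, where $P$ has coefficients in $K_{(\pi)}$ and nonzero reduction $\bar P$. Since $D^if=\pi^{-N}(\pm cx)^iP^{(i)}(y)$ lies in $A$, we have $\bar P^{(i)}(\bar y)=0$ for $0\leq i<N$. By \eqref{red}, $\bar y\notin\kappa(\bar x)$. Hence $\ell\geq2N$. So $D^\ell f$ has $\pi$-order at least $\ell-N\geq\ell/2$.
\end{proof}

Taking $\ell=1$ we find that
\begin{equation}\label{plinth}
D(A)\cap K=cxK .
\end{equation}
In particular $c\mid c'$ in every triple $(x,y',z')$ obtained from ours by lemma \ref{move}. All these triples are therefore thick, and they give walls
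\[
W_Q=A\cap L[y-Q],\qquad Q\in xL[x].
\]

\subsection{The vertex of $D$}

\begin{theorem}\label{isolated}
If $E\in\LND$ and $\ker E\neq K$, then some wall $W_Q$ separates $E$ from $D$.
\end{theorem}

The idea is that the roots in $y$ of an element of $\ker E$ must on average be close to each other near $x=\infty$. Their centre will be $Q$.

\begin{proof}
Neither of $\ker E$ and $K$ contains the other. So $\sigma+d(x)>0$, and we can choose $f\in\ker E\setminus K$. Let $\ell,a,j$ be as in lemma \ref{divis}, and write
\[
f=a\prod_{i=1}^\ell(y-\eta_i)
\]
over an algebraic closure of $L((1/x))$. Let $\deg$ be the unique extension to this field of the degree in $x$, and put $\deg^+=\max(0,\deg)$. Finally put
\[
\delta=\max\{d(Dg)-d(g)\mid g\in A,\ Dg\neq0\},\qquad \xi=\delta-\sigma .
\]
By lemma \ref{basic}(1) the maximum exists and $\xi\leq d(x)$.

\medskip\noindent
\emph{Step 1: $d(\Delta)\geq\xi\deg\Delta$ for nonzero $\Delta\in K$.}
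Let $\Delta'=\partial\Delta/\partial x$. Then $\{\Delta,g\}=\Delta'D(g)$. If $\Delta'\neq0$, choose $g$ attaining $\delta$. Lemma \ref{basic}(1) gives $d(\Delta)\geq d(\Delta')+\xi$, and the claim follows by induction.

\medskip\noindent
\emph{Step 2: $\xi>0$ and $\ell\sigma\leq j\xi$.}
Since $d(f)=0$, we have $d(D^if)\leq i\delta$ for all $i$. Lemma \ref{divis} and $d(c)\geq4\sigma$ give
\[
2\ell\sigma+(\ell-j)d(x)\leq\ell\delta=\ell\sigma+\ell\xi .
\]
As $\ell>j$ and $\sigma+d(x)>0$, this shows that $\xi>0$. Using $d(x)\geq\xi$ we obtain $\ell\sigma\leq j\xi$. In particular $j\geq0$.

\medskip\noindent
\emph{Step 3: the roots are close on average.}
Let $P(\tau)=\exp(\tau D)f=\sum_iP_i\tau^i$. Then $d(P_i)\leq i\delta$. Consider
\[
\Psi(\theta)=\Res_\tau\bigl(P(\tau),P(\tau+\theta)\bigr),\qquad
\Phi(\theta)=a^{2\ell}\prod_{i,i'=1}^{\ell}(\theta+\eta_i-\eta_{i'}),
\]
and let $\Psi_p\in A$ and $\Phi_p\in L(x)$ be the coefficients of $\theta^p$, for $0\leq p\leq\ell^2$. The polynomial $P$ is obtained from $f$ by substituting $y\pm cx\tau$ for $y$. So the product formula for resultants gives
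\[
\Psi_p=\pm(cx)^{\ell^2+p}\Phi_p\in A\cap L(x)=K .
\]
On the other hand, $\Psi$ is a polynomial in the $P_i$ and $\theta$. It is isobaric of weight $\ell^2$ when $P_i$ has weight $i$ and $\theta$ has weight $-1$. Therefore $d(\Psi_p)\leq(\ell^2+p)(\sigma+\xi)$. If $\Phi_p\neq0$, steps 1 and 2 now give
\[
\deg\Phi_p\leq(\ell^2+p)\,\sigma/\xi\leq2\ell j .
\]
By Gauss's lemma, $\max_p\deg\Phi_p=2\ell\deg a+\sum_{i,i'}\deg^+(\eta_i-\eta_{i'})$. So, after renumbering the roots,
\begin{equation}\label{close}
\sum_i\deg^+(\eta_i-\eta_1)\leq2(j-\deg a).
\end{equation}

\medskip\noindent
\emph{Step 4: the choice of $Q$.}
The average of the conjugates of $\eta_1$ over $L((1/x))$ is a Laurent series in $1/x$. Let $Q\in xL[x]$ be the sum of its terms with positive exponent of $x$. Choose a Galois automorphism $\gamma$ for which $\deg^+(\gamma\eta_1-\eta_1)$ is maximal. Then $\deg^+(Q-\eta_1)\leq\deg^+(\gamma\eta_1-\eta_1)$, and the ultrametric inequality gives
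\[
\deg^+(\eta_i-Q)\leq\deg^+(\eta_i-\eta_1)+\deg^+(\eta_i-\gamma\eta_1).
\]
As $\gamma$ preserves $\deg$ and permutes the roots, \eqref{close} implies
\[
\sum_i\deg^+(\eta_i-Q)\leq4(j-\deg a).
\]

Let $(x,y',z')$ be the triple given by $Q$. We compute $N_x$ and $N_{z'}$ in this triple. By Gauss's lemma and $\deg a\geq-j$,
\[
N_x(f)=\deg a+\sum_i\deg^+(\eta_i-Q)\leq4j-3\deg a\leq7j .
\]
The leading coefficient of $f$ in $y'$ is an $L^*$-multiple of $a$, so $N_{z'}(f)\geq j\geq0$.

If $N_{z'}(f)=0$, then $j=0$. In that case $\sigma=0$ by step 2, and $f\in L[y']\setminus L$. So $E$ would kill $R[y']$, which contradicts $h\geq1$. Hence $f$ is $z'$-heavy. Thus $E\in S_{z'}$, whereas $D\in S_x$.
\end{proof}

\subsection{The free factor}

\begin{lemma}\label{stab}
The stabilizer of $K$ in $G$ is $U$.
\end{lemma}

\begin{proof}
Clearly $U$ preserves $K$. Suppose that $g(K)=K$. Then $g(T_1),\ldots,g(T_r),g(x)$ is another coordinate system of the polynomial ring $K$, so $gDg^{-1}\in k^*D$. By \eqref{plinth}, $g$ permutes the prime factors of $cx$ up to scalars. Pairwise algebraic dependence divides these factors into classes of distinct sizes $1,4,5,\ldots$. So $g(x)=\mu x$ with $\mu\in k^*$, and $g$ acts on $T_i$ by an affine map preserving $\Omega_i$. Thus $g$ fixes $R$ pointwise.

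Since $D(g(y))\in k^*cx$, we have $g(y)=\lambda y+q$ with $\lambda\in k^*$ and $q\in K$. Let $\pi\mid c$ be prime and $\kappa=\Frac(R/\pi)$. In $\kappa\otimes_RA$, the algebraic closure of $\kappa[\bar x]$ is $\kappa[X]$. So $g$ induces an affine substitution in $X$. By \eqref{red} it fixes the two roots of $\bar x$, as they have different multiplicities. Hence it is the identity. This gives $\mu=1$ and $(1-\lambda)\bar y=\bar q\in\kappa[\bar x]$, so that $\lambda=1$ and $\pi\mid q$. Therefore $c\mid q$.

Finally $(y+q)^m+c^mT_1=x\,g(z)$ vanishes in $A_L/xA_L=L[y,z]/(y^m+c^mT_1)$. This forces $x\mid q$. So $q=aD(y)$ for some $a\in K$. Then $g$ and $\exp(aD)$ agree on $R$, $x$ and $y$, and so they are equal.
\end{proof}

\begin{theorem}\label{free}
For $n\geq3$ and any field $k$ of characteristic zero, there is a subgroup $H\supseteq\TA_n(k)$ such that $\GA_n(k)=U*H$.
\end{theorem}

\begin{proof}
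Let $v$ be the vertex of $D$. The side on which a derivation lies depends only on its kernel. So by theorem \ref{isolated}, $v$ consists exactly of the elements of $\LND$ with kernel $K$. This has three consequences.

First, the stabilizer of $v$ is $U$, by lemma \ref{stab}. Second, $v$ is not in the orbit of $v_0$, because $v_0$ contains derivations with different kernels. Third, every edge at $v$ is one of the $W_Q$. Now $\exp(aD)$ maps $W_Q$ to $W_{Q\mp acx}$, and different polynomials in $xL[x]$ give different walls. So $U$ acts freely on the edges at $v$.

The group $G$ acts without inversion on the barycentric subdivision of the tree. By \cite[I.5.4]{Ser} it is the fundamental group of the quotient graph of groups. The wall $W_0$ joins $v$ to $v_0$, as $D_z=D_X$. Its two endpoints and its midpoint lie in three different orbits. We may therefore use a tree of representatives containing $v$ and $v_0$. The vertex group $U$ has only trivial incident edge groups, so it is a free factor. The other factor $H$ is generated by the remaining vertex groups and the stable letters. It contains the stabilizer of $v_0$, and hence $\TA_n(k)$.
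\end{proof}

\begin{corollary}\label{notglin}
Let $a\in K\setminus\{0\}$ and let $\varphi$ be tame. Then $\varphi\exp(aD)$ is not a product of commutators and conjugates of tame maps. In particular $\exp(aD)$ is not shifted linearizable and does not lie in $\GLIN_n(k)$. The subgroup of $\GA_n(k)$ generated by all $\Ga$-actions is not perfect.
\end{corollary}

\begin{proof}
Use the retraction of $U*H$ onto the abelian group $U\cong(K,+)$ which kills $H$.
\end{proof}

\section{Generators of $\GA_n(k)$ and conjectures}\label{final}

\subsection{Known conjectures}

Two further groups are considered in \cite{MP}. The group $\GLFD_n(\C)$ is generated by the exponentials of locally finite derivations. The group $\GLF_n(k)$, from \cite{FM}, is generated by the automorphisms whose iterates have bounded degree. Each of $\GLIN_n$, $\GLND_n$, $\GLFD_n$ and $\GLF_n$ has been conjectured to equal $\GA_n$. Over $\C$ they are related as follows \cite[section 4.3]{MP}:
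\begin{equation}\label{incl}
\TA_n\ \subseteq\ \left\{\begin{array}{c}\GLIN_n\\[2pt] \GLND_n\end{array}\right\}\ \subseteq\ \GLFD_n\ \subseteq\ \GLF_n\ \subseteq\ \GA_n .
\end{equation}
Corollary \ref{notglin} shows that $\GLND_n\not\subseteq\GLIN_n$. For the other comparisons we need one more construction.

\subsection{An automorphism crossing three walls}

Put $t=T_1T_2\cdots T_r$. Let $e\in\{1,2\}$, and let $b$ be a large even integer. Set
\[
\alpha=\frac{(t+1)^b}{t-1},\qquad \beta=\frac{(t-1)^b}{(t+1)^e},\qquad
u=\exp(\alpha XD_X),\qquad w=\exp(-\beta ZD_Z).
\]
Then $u$ and $w$ are $L$-automorphisms of $A_L$, with
\[
u(X)=X,\quad u(Y)=Y+\alpha X^2,\qquad w(Z)=Z,\quad w(Y)=Y+\beta Z^2 .
\]
Note that $w$ preserves $A_+=A[1/(t+1)]$ and that $u$ preserves $A_-=A[1/(t-1)]$.

The derivation $u^{-1}(ZD_Z)u$ sends $X,Y,Z$ to polynomials in $\alpha$ over $A$ which do not depend on $b$. So for large $b$ its product with $\beta$ preserves $A_+$, and $u^{-1}wu$ is an automorphism of $A_+$. Likewise $w^{-1}uw$ is an automorphism of $A_-$. As $A=A_+\cap A_-$, we obtain
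\[
F_e:=w^{-1}u^{-1}wu\in\GA_n(k).
\]

Apply to $(X,Y,Z)$ the three maps
\[
\gamma_1=w^{-1},\qquad \gamma_2=w^{-1}u^{-1}=F_eu^{-1}w^{-1},\qquad \gamma_3=w^{-1}u^{-1}w=F_eu^{-1}.
\]
By three applications of lemma \ref{move}, the images become triples $(x_i,y_i,z_i)$ after scaling their entries by elements of $L^*$. Their constants satisfy $y_i=c_i\gamma_i(Y)$. Working in $A_+$ and in $A_-$, we read off
\[
c_1=(t+1)^e,\qquad c_2=(t-1)(t+1)^e,\qquad c_3=t-1 .
\]
So the triples are thick. In the same way we find $\nu,\nu'\in k^*$ with
\begin{equation}\label{cores}
y_2\equiv\nu x_2^2\pmod{t-1},\qquad y_2\equiv\nu'z_2^2\pmod{t+1},
\end{equation}
and we see that $y_i$ is transcendental modulo each prime dividing $c_i$. It is so modulo the other primes as well, since $D_{x_i}(y_i)=\pm c_ix_i$. Hence the walls of these triples are $V_i=R[y_i]$.

We have $\gamma_1(Z)=Z$, $\gamma_1(X)=\gamma_2(X)$, $\gamma_2(Z)=\gamma_3(Z)$ and $\gamma_3(X)=F_e(X)$. By theorem \ref{tree} and corollary \ref{base}, the edges $V_1,V_2,V_3$ therefore form a path from $v_0$ to $F_ev_0$.

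\begin{lemma}\label{middle}
The orbit of $V_2$ under $G$ contains neither $V_1$ nor $V_3$. If $e=2$ and $g\in G$ preserves $V_2$, then $g$ preserves each side of $V_2$, and $\Jac(g)$ is a root of unity.
\end{lemma}

\begin{proof}
Suppose that $g(V_i)=V_j$. Since these are polynomial rings, $gD_{y_i}g^{-1}\in k^*D_{y_j}$. The parts of $A$ of degree $1$ and $-1$ in the Laurent grading of $V_i$ are $V_ix_i$ and $V_iz_i$. So $g$ maps $\{x_i,z_i\}$ to $\{x_j,z_j\}$ up to scalars in $k^*$. Comparing eigenvalues gives $g(c_i)\in k^*c_j$. But $c_1,c_2,c_3$ have $e$, $e+1$ and $1$ prime factors, counted with multiplicity. This proves the first claim.

Now let $e=2$ and $i=j=2$, and drop the index. By the multiplicities in $c$, the map $g$ preserves both $t-1$ and $t+1$ up to scalars. So $g(t)=t$. Modulo $t-1$, \eqref{cores} gives $z\equiv\nu^mx^{2m-1}$, with $x$ transcendental over $k$. Thus $g$ cannot exchange $x$ and $z$ up to scalars. So $g(x)=\mu x$ and $g(z)=\mu'z$ with $\mu,\mu'\in k^*$, and the sides are preserved.

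Since $g(t)=t$, the map $g$ permutes the $T_i$ up to scalars with product $1$. Hence $g(y)=\lambda y+q$ with $\lambda\in k^*$ and $q\in R$. The relation $xz=y^m+c^mT_1$ gives $q=0$ and $\lambda^m=\mu\mu'$, while \eqref{cores} gives $\lambda=\mu^2=\mu'^2$. So $\lambda^{2m-2}=1$. Applying $g$ to $\{x,y\}=\pm cx$ shows that $\Jac(g)=\pm\lambda$.
\end{proof}

\subsection{The chain of subgroups}

\begin{theorem}\label{chain}
Let $n\geq3$ and let $k$ have characteristic zero.
\begin{enumerate}
\item The linearizable map $F_2(2I)F_2^{-1}$ is not in $\GLND_n(k)$. In particular $\GLND_n(k)$ is not normal.
\item There is an automorphism of order four outside the group generated by $\GLIN_n(k)$ and all squares of automorphisms.
\item $F_2\notin\GLF_n(k)$.
\end{enumerate}
Consequently, over $\C$ every inclusion in \eqref{incl} is strict, and neither of $\GLIN_n$ and $\GLND_n$ contains the other.
\end{theorem}

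\begin{proof}
Take $e=2$, and let $\Lambda$ be $k^*$ modulo the roots of unity. Orient $V_2$ along the path from $v_0$ to $F_2v_0$. Give each edge $g(V_2)$ the transported orientation and the label $[\Jac g]\in\Lambda$. By lemma \ref{middle}, both are well defined. For $g\in G$, let $\chi(g)\in\Z[\Lambda]$ be the signed sum of the labels on a path from $v_0$ to $gv_0$, where edges outside the orbit of $V_2$ count as zero. In a tree this does not depend on the path. We have
\[
\chi(gg')=\chi(g)+[\Jac g]\,\chi(g'),\qquad \chi(F_2)=[1].
\]

(1) The map $\chi$ vanishes on $\GL_n(k)$. On the automorphisms of Jacobian one it is a homomorphism to a free abelian group. It therefore kills every $\exp(E)$ with $E\in\LND$, since $\exp(E)=\exp(E/i)^i$ for all $i\geq1$. So $\chi$ vanishes on $\GLND_n(k)$. However,
\[
\chi\bigl(F_2(2I)F_2^{-1}\bigr)=[1]-[2^n]\neq0 .
\]

(3) Summing the coefficients of $\chi$ gives a homomorphism $G\to\Z$ with value $1$ at $F_2$. If the iterates of $g$ have bounded degree, then this homomorphism is bounded on them by corollary \ref{base}. So it vanishes at $g$, and hence on $\GLF_n(k)$.

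(2) Now take $e=1$. Count modulo $2$ the edges in the orbit of $V_2$ on a path from $v_0$ to $gv_0$. This defines a homomorphism $\varepsilon:G\to\Z/2\Z$ which kills $\GLIN_n(k)$ and all squares. By lemma \ref{middle}, $\varepsilon(F_1)=1$. Let $s$ be the linear map of order four which sends $(X,Y,Z)$ to $(Z,-Y,-X)$ and fixes the other variables. As $m$ is odd, $s(t)=-t$. As $b$ is even, $sus^{-1}=w$ and $sws^{-1}=u$. Therefore
\[
F_1s=(uw)^{-1}s\,(uw).
\]
This element of $G$ has order four, and $\varepsilon(F_1s)=1$.

The exponential of a locally finite derivation is a square, so (2) gives $\GLFD_n(\C)\neq\GLF_n(\C)$. By (1) and corollary \ref{notglin}, the groups $\GLIN_n(\C)$ and $\GLND_n(\C)$ are incomparable. So both differ from $\TA_n(\C)$ and from $\GLFD_n(\C)$.
\end{proof}

\subsection{Adding a variable}

\begin{remark}
The difference between the two questions of the introduction disappears after adding one variable $T$:
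\[
\GLND_n(k)\subseteq\GLIN_{n+1}(k),\qquad \GLIN_n(k)\subseteq\GLND_{n+1}(k).
\]
The first inclusion uses Smith's trick \cite{Smi}. The map $\exp(E)$ is a commutator of $\exp(TE)$ with a translation of $T$, and translations lie in the normal subgroup $\GLIN_{n+1}(k)$. For the second, extend a linearizable map $g$ by $T\mapsto\Jac(g)^{-1}T$. The result is conjugate to an element of $\textup{SL}_{n+1}(k)$, so it is a product of exponentials.
\end{remark}

Thus our obstruction does not survive stabilization, and it leaves the following open.

\begin{prob}
Is $\exp(D)$ stably tame? Is every linearizable automorphism stably tame?
\end{prob}

Theorem \ref{free} and theorem \ref{chain}(2) deal with unipotent and finite subgroups. We do not know what happens for tori.

\begin{prob}
Is there an algebraic $\C^*$-action on some $\C^n$ which is not contained in $\GLIN_n(\C)$?
\end{prob}

\end{document}
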